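\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\P}{\mathcal{P}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Sharp $W^2_\delta$ estimates for subsolutions]{Sharp second order $L_\delta$ estimates for subsolutions of Pucci equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal exponent in the $W^2_\delta$ estimate for subsolutions of the elliptic Pucci equation, in every dimension $n\ge2$ and for every ellipticity ratio $\kappa>1$, and we prove a weak type estimate at that exponent with a free term in $L_n$. The optimal exponent coincides with the lower bound of Nascimento and Teixeira. It is of order $\kappa^{1-n}$, so for $n\ge3$ and large $\kappa$ it is far below the threshold given by radial examples. For the parabolic equation we show that the optimal exponent is comparable to $\kappa^{-n^2/(n+1)}$, and that it equals $2/(1+\sqrt\kappa)$ when $n=1$.
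\end{abstract}

\maketitle

\section{Introduction}
This paper is concerned with subsolutions of the Pucci equations
\[
-\P^+(D^2u)=f\quad\mbox{and}\quad v_t-\P^+(D^2v)=f,
\]
where $\P^+(M)=\Lambda\Tr M^+-\lambda\Tr M^-$ and $\P^-(M)=-\P^+(-M)$. Throughout, $0<\lambda<\Lambda$ and $\kappa:=\Lambda/\lambda$. Dong and Kitano \cite[Theorems 3.1 and 3.4]{DK} proved that such subsolutions satisfy
\begin{align}
\|D^2u\|_{L_\delta(B_{1/2})}&\le C(\|f\|_{L_n(B_1)}+\|u\|_{L_\infty(B_1)}),\label{ell}\\
\|v_t\|_{L_\delta(Q_{1/2})}+\|D^2v\|_{L_\delta(Q_{1/2})}&\le C(\|f\|_{L_{n+1}(Q_1)}+\|v\|_{L_\infty(Q_1)})\label{par}
\end{align}
for some unspecified $\delta\in(0,1)$. We ask how large $\delta$ can be.

For $n\ge2$ and $1\le k\le n-1$, set
\[
L_k:=\frac{k\kappa}{n-k},\qquad q_k(s):=(1-s)^k(1+L_ks)^{n-k}.
\]
Let $\eps_k$ be the unique number in $(0,1)$ with $\int_0^1s^{-\eps_k}q_k'(s)\,ds=0$, and put
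\begin{equation}\label{dE}
\delta_E:=\min_{1\le k\le n-1}\eps_k .
\end{equation}
We prove the following two results.
\begin{itemize}
\item[(1)] For every $n\ge2$ and $\kappa>1$, the estimate \eqref{ell} holds if and only if $\delta<\delta_E$. At $\delta=\delta_E$ it holds with weak $L_\delta$ in place of $L_\delta$.
\item[(2)] The supremum $\delta_P$ of the exponents for which \eqref{par} holds satisfies
\[
(n+2)^{-n}\kappa^{-n^2/(n+1)}\le\delta_P\le C(n)\,\kappa^{-n^2/(n+1)}.
\]
If $n=1$, then $\delta_P=2/(1+\sqrt\kappa)$, and at this exponent the weak estimate holds and the strong one fails.
\end{itemize}
The estimates are Theorems \ref{tE} and \ref{tP}, which also cover viscosity subsolutions. The matching examples are Theorems \ref{sE} and \ref{sP}. Corollary \ref{cLp} weakens the assumption $f\in L_n$.

Estimates of the form \eqref{ell} go back to Lin \cite{L} and Caffarelli \cite{C}. Armstrong, Silvestre, and Smart \cite{ASS} showed that the exponent is at most $2/(\kappa+1)$ in the plane and conjectured that this is optimal. Lower bounds polynomial in $1/\kappa$ were obtained by Le \cite{Le}, Mooney \cite{M}, and Nascimento and Teixeira \cite{NT23}. The last paper also derives the upper bound $n/((n-1)\kappa+1)$, which equals $\eps_{n-1}$, from radial functions.

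The work closest to ours is the recent paper of Nascimento and Teixeira \cite{NT26}. They introduced the number \eqref{dE} and proved the estimate for $f=0$ and $\delta<\delta_E$. Their range was known to be optimal when the minimum in \eqref{dE} is attained at $k=n-1$. This is the case for $n=2$, which settled the conjecture of \cite{ASS}, and for $n=3$, $\kappa\le4$. For $n\ge3$ and large $\kappa$, a gap remained between a lower bound of order $\kappa^{1-n}$ and an upper bound of order $\kappa^{-1}$. Result (1) closes this gap in all cases. In particular, the optimal exponent is
\begin{equation}\label{values}
\begin{aligned}
\delta_E&=\frac{\kappa+10-\sqrt{\kappa^2+20\kappa+4}}{2(\kappa+2)}&&\mbox{if }n=3,\ \kappa\ge4,\\
\delta_E&=(1+o(1))\,n(n-1)^n\kappa^{1-n}&&\mbox{as }\kappa\to\infty .
\end{aligned}
\end{equation}
Our proof of the estimate uses two ideas from \cite{NT26}: the Jacobian on the contact set is bounded in terms of $q_k$, and the bound is integrated over all openings. We arrange the argument on a torus, where it is short and also yields the endpoint and the free term.

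The parabolic estimate originates in the work of Wang \cite{W}. Quantitative exponents were given by Daniel \cite{Da} and improved by Sen \cite{S}, who obtained the order $\kappa^{-n}$ for $\lambda=1$ and $f=0$. Result (2) improves this power of $\kappa$ and shows that the new power is optimal. For large $\kappa$ the parabolic exponent is therefore much smaller than the elliptic one. We do not determine the exact value of $\delta_P$ when $n\ge2$.

Our examples are built from laminates of diagonal matrices, in the manner of Conti, Faraco, and Maggi \cite{CFM} and Astala, Faraco, and Sz\'ekelyhidi \cite{AFS}. Chen, Trudinger, and Wang \cite{CTW} used a stopped splitting process of the same kind as our elliptic one, governed by a tridiagonal matrix, to show that their $L_p$ maximum principle is sharp. In their problem a small free term is allowed, whereas here the homogeneous inequality has to hold at every point. Separate oscillations in space and in time were used by Dong and Li \cite{DL} for parabolic equations in one space dimension.

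Section 2 fixes the notation and reduces matters to smooth functions. The estimates are proved in Section 3, and their optimality in Section 4.

\section{Notation}
The following symbols are used throughout.
\begin{itemize}
\item $B_r$ is the ball of radius $r$ about the origin of $\R^n$, and $Q_r=B_r\times(-r^2,0)$.
\item $|M|=\Tr M^++\Tr M^-$ for a symmetric matrix $M$. For $z\in\R^N$, the vectors $z^\pm$ have entries $z_i^\pm=\max\{\pm z_i,0\}$, and $|z|=\sum|z_i|$.
\item $\Pi(z)=\prod_{i=1}^N(1+z_i)$ for $z\in\R^N$.
\item $G(z)=\sum_{i=1}^n(z_i^+-\kappa z_i^-)$ for $z\in\R^n$. Thus $-\P^+(M)=\lambda G(z)$ when $z$ lists the eigenvalues of $-M$.
\item $\Theta_u(x)$ is the infimum of all $a\ge0$ such that, for some $\xi\in\R^n$,
\[
u(y)\le u(x)+\xi\cdot(y-x)+\tfrac a2|y-x|^2\quad\mbox{for all }y\in B_1 .
\]
\item $\Theta_v(x,t)$ is the infimum of all $a\ge0$ such that, for some $\xi\in\R^n$,
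\[
v(y,s)\le v(x,t)+\xi\cdot(y-x)+\tfrac a2|y-x|^2+a(t-s)
\]
for all $(y,s)\in Q_1$ with $s\le t$.
\end{itemize}
Lengths of points and gradients are Euclidean. For continuous $u$ and $v$, the functions $\Theta_u$ and $\Theta_v$ are Borel measurable. Unless stated otherwise, $C$ depends only on $n,\lambda,\Lambda$.

\begin{dfn}
Let $f\in L_n(B_1)$. A bounded continuous function $u$ is a \emph{strong subsolution} if $u\in W^2_{n,\rm loc}(B_1)$ and $-\P^+(D^2u)\le f$ a.e. in $B_1$. It is a \emph{subsolution} if it is a strong subsolution, or if $f$ is continuous and the inequality holds in the viscosity sense. For $v_t-\P^+(D^2v)\le f$ in $Q_1$ we use the same terms, with $L_{n+1}(Q_1)$ and $W^{2,1}_{n+1,\rm loc}(Q_1)$.
\end{dfn}

\begin{lem}\label{approx}
Let $u$ be a subsolution and $D\subset B_1$ be compact. There are functions $u_j$, smooth near $D$, such that $u_j\to u$ uniformly on $D$ and
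\[
\limsup_{j\to\infty}\|(-\P^+(D^2u_j))^+\|_{L_n(D)}\le\|f\|_{L_n(B_1)} .
\]
If $u$ is a strong subsolution, we can also require $D^2u_j\to D^2u$ a.e. in $D$. The corresponding statements hold in the parabolic case, with $L_{n+1}$ norms and with a.e. convergence of the time derivatives as well.
\end{lem}
\begin{proof}
Strong subsolutions are simply mollified. In the viscosity case, the sup-convolutions $u^\eps$ are semiconvex and converge locally uniformly to $u$. They satisfy $-\P^+(D^2u^\eps)\le f+o(1)$ a.e. near $D$, where $D^2u^\eps$ is the Alexandrov Hessian; see \cite[Appendix]{CIL}. For fixed $\eps$, the Hessians of the mollifications of $u^\eps$ are bounded from below and converge a.e. to $D^2u^\eps$. Dominated convergence therefore applies to the positive part of $-\P^+$ of these Hessians, and we take a diagonal sequence. In the parabolic case we use the sup-convolution in $(x,t)$, whose time derivative is locally bounded.
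\end{proof}

\section{Endpoint \texorpdfstring{$W^{2,1}_\delta$}{W21} estimates}
\subsection{Elliptic Case}
We begin with the weak type estimate at the exponent \eqref{dE}.

\begin{thm}\label{tE}
Let $n\ge2$, let $u$ be a subsolution of $-\P^+(D^2u)=f$ in $B_1$, and put $A=\|f\|_{L_n(B_1)}+\|u\|_{L_\infty(B_1)}$. Then
\[
|B_{1/2}\cap\{\Theta_u>h\}|\le C(A/h)^{\delta_E}\quad\mbox{for all }h>0 .
\]
If $u$ is a strong subsolution, the same bound holds for $|D^2u|$ in place of $\Theta_u$. In particular, \eqref{ell} holds for every $\delta<\delta_E$, with a constant depending also on $\delta$.
\end{thm}

Consider a function $\Phi(w)=\sum_{i=1}^N(\alpha_iw_i^+-\beta_iw_i^-)$ on $\R^N$ with positive coefficients. We call $\delta\in(0,1)$ \emph{admissible for} $\Phi$ if
\begin{equation}\label{adm}
\delta\int_s^1\sigma^{-\delta-1}\big(\Pi(\sigma w)-1\big)\,d\sigma\le1
\end{equation}
whenever $0<s<1$, $w\in[-1,\infty)^N$, and $\Phi(w)\le0$. Allowing every lower limit $s$ is what gives the endpoint estimate.

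\begin{lem}\label{kernel}
The numbers $\eps_k$ are well defined, and
\begin{equation}\label{Jk}
J_k(\delta):=\delta\int_0^1s^{-\delta-1}(q_k(s)-1)\,ds
\end{equation}
satisfies $J_k(\eps_k)=1$ and $J_k(\delta)<1$ exactly for $0<\delta<\eps_k$. Moreover, $\delta_E$ is admissible for $G$.
\end{lem}
\begin{proof}
Since $q_k(0)=1$ and $q_k(1)=0$, integration by parts gives
\[
J_k(\delta)-1=\int_0^1s^{-\delta}q_k'(s)\,ds\quad\mbox{for }0<\delta<1.
\]
The function $\log q_k$ is strictly concave on $[0,1)$, and $q_k'(0)=k(\kappa-1)>0$. Hence $q_k'$ changes sign once in $(0,1)$, from positive to negative, at a point $s_k$. It follows that $\int_0^1(s/s_k)^{-\delta}q_k'(s)\,ds$ increases strictly from $-1$ to $+\infty$ as $\delta$ runs through $(0,1)$. This proves the first assertion. We also see that there is $r_k\in(0,1)$ with $q_k>1$ on $(0,r_k)$ and $q_k<1$ on $(r_k,1]$.

Let $\delta=\delta_E$, let $w\in[-1,\infty)^n$ satisfy $G(w)\le0$, and let $k$ be the number of negative entries of $w$. If $k=0$ then $w=0$, and if $k=n$ then $\Pi(\sigma w)\le1$. In both cases \eqref{adm} is clear. Otherwise, let $-t\in[-1,0)$ be the mean of the negative entries. The other entries have mean at most $L_kt$. Applying the arithmetic--geometric mean inequality to each group, as in \cite{NT26}, we get $\Pi(\sigma w)\le q_k(t\sigma)$ for $0\le\sigma\le1$. The left side of \eqref{adm} is thus at most
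\[
t^\delta\,\delta\int_{ts}^tr^{-\delta-1}(q_k(r)-1)\,dr .
\]
If $ts\ge r_k$, this is nonpositive. If $ts<r_k$, it increases when the lower limit is replaced by $0$. Since $J_k(\delta)\le1$ and $q_k\ge0$, it is then at most
\[
t^\delta\Big(J_k(\delta)-\delta\int_t^1r^{-\delta-1}(q_k(r)-1)\,dr\Big)
\le t^\delta\Big(1+\delta\int_t^1r^{-\delta-1}dr\Big)=1 .\qedhere
\]
\end{proof}

The next lemma serves both the elliptic and the parabolic case.

\begin{lem}\label{tail}
Let $\delta$ be admissible for $\Phi$, and let $(X,m)$ be a probability space. Suppose that $\Theta:X\to[1,\infty)$ and $z:X\to\R^N$ are bounded and measurable, that $z_i\ge-\Theta$ for all $i$, and that
\begin{equation}\label{area}
\int_{\{\Theta\le a\}}\Pi(z/a)\,dm\ge1\quad\mbox{for all }a\ge1 .
\end{equation}
Then, with $F=\Phi(z)^+$ and $C=C(\Phi,\delta)$,
\[
m(\Theta+|z|>h)\le Ch^{-\delta}\Big(1+\int_XF^N\,dm\Big)\quad\mbox{for all }h>0 .
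\]
\end{lem}
\begin{proof}
At each point, let $w=\theta z^+-z^-$, where $\theta\in[0,1]$ is the largest number for which $\Phi(w)\le0$. Then
\[
-\Theta\le w_i\le C\Theta,\qquad0\le z_i-w_i\le CF .
\]
In particular $|z|\le C(\Theta+F)$. Expanding the product, we obtain for $a\ge\Theta$
\[
\Pi(z/a)\le\Pi(w/a)+C(1+F^N)/a .
\]
Put $I=1+\int F^Ndm$. By \eqref{area},
\[
m(\Theta>a)\le\int_{\{\Theta\le a\}}\big(\Pi(w/a)-1\big)\,dm+\frac{CI}a .
\]
Fix $h>1$, multiply by $\delta a^{\delta-1}$, and integrate over $1<a<h$. The left side becomes $\int\min\{\Theta,h\}^\delta dm-1$. The last term contributes at most $CI$, because $\delta<1$. At a point where $\Theta<h$, the substitution $\sigma=\Theta/a$ and \eqref{adm}, applied to $w/\Theta$, give
\[
\delta\int_\Theta^ha^{\delta-1}\big(\Pi(w/a)-1\big)\,da
=\Theta^\delta\,\delta\int_{\Theta/h}^1\sigma^{-\delta-1}\big(\Pi(\sigma w/\Theta)-1\big)\,d\sigma\le\Theta^\delta .
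\]
By Fubini's theorem,
\[
h^\delta m(\Theta>h)+\int_{\{\Theta\le h\}}\Theta^\delta dm-1\le\int_{\{\Theta\le h\}}\Theta^\delta dm+CI .
\]
The two integrals cancel, so $m(\Theta>h)\le CIh^{-\delta}$. Also $m(F>h)\le I/h\le Ih^{-\delta}$. Both bounds are trivial for $h\le1$, and the lemma follows from $|z|\le C(\Theta+F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tE}]
\emph{Step 1: periodic functions.} Let $U$ be a smooth function on $X=\R^n/(2\Z)^n$, and let $m$ be the normalized Lebesgue measure. We also regard $U$ as a function on $\R^n$. Let $z$ list the ordered eigenvalues of $-D^2U$, and let $\Theta(x)$ be the least $a\ge1$ such that
\[
U(y)\le U(x)+DU(x)\cdot(y-x)+\tfrac a2|y-x|^2\quad\mbox{for all }y\in\R^n .
\]
Then $\Theta$ is bounded and $z_i\ge-\Theta$.

Given $a\ge1$ and $p\in\R^n$, let $x$ maximize $U-\frac a2|\cdot-p|^2$. Then $\Theta(x)\le a$ and $p=x-DU(x)/a$. Hence the smooth map $x\mapsto x-DU(x)/a$ of $X$ sends the closed set $\{\Theta\le a\}$ onto $X$. Its Jacobian is $\Pi(z/a)$, which is nonnegative on this set. The area formula gives \eqref{area}, and Lemmas \ref{kernel} and \ref{tail} yield
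\begin{equation}\label{per}
m(\Theta+|D^2U|>h)\le Ch^{-\delta_E}\Big(1+\big\|(-\P^+(D^2U))^+\big\|_{L_n(X)}^n\Big).
\end{equation}

\emph{Step 2: localization.} By homogeneity we may assume $A=1$. Take $u_j$ from Lemma \ref{approx} with $D=\overline B_{7/8}$; we may assume $|u_j|\le2$ on $D$. Fix a smooth convex function $g$ on $\R$ with $g(s)=0$ for $s\le-1$ and $g(s)=s$ for $s\ge1$. Then $0\le g'\le1$ and $g(s)\ge s$. Fix a smooth function $\phi$ with $|\phi|\le4$, $\phi=-4$ in $B_{1/2}$, and $\phi=4$ outside $B_{3/4}$. The function
\[
U_j=\phi+g(u_j-\phi)
\]
equals $u_j$ in $B_{1/2}$ and equals $4$ in $D\setminus B_{3/4}$. Extend it by $4$ to $[-1,1]^n$, and then periodically. By convexity of $g$,
\[
D^2U_j\ge g'D^2u_j+(1-g')D^2\phi\quad\mbox{in }D .
\]
Since $\P^+(M+M')\ge\P^+(M)+\P^-(M')$, we get $-\P^+(D^2U_j)\le(-\P^+(D^2u_j))^++C$ in $D$. So, for large $j$, the right side of \eqref{per} for $U_j$ is at most $Ch^{-\delta_E}$.

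The functions $U_j$ converge uniformly to a function $U$ with $U=u$ in $B_{1/2}$ and $U\ge u$ in $B_1$. Let $\Theta_j$ be associated with $U_j$ as in Step 1. Suppose that $x\in B_{1/2}$ and $\Theta_j(x)\le h$ for infinitely many $j$. Testing the definition of $\Theta_j(x)$ with $|y-x|=1$ shows that $DU_j(x)$ is bounded along these $j$. Passing to a subsequence, we get $\Theta_u(x)\le h$. Therefore
\[
B_{1/2}\cap\{\Theta_u>h\}\subset\liminf_{j\to\infty}\{\Theta_j>h\},
\]
and Fatou's lemma gives the bound for $\Theta_u$. For a strong subsolution, $D^2U_j\to D^2u$ a.e. in $B_{1/2}$, and Fatou's lemma gives the bound for $|D^2u|$. Integrating this bound in $h$ proves \eqref{ell} for $\delta<\delta_E$.
\end{proof}

The exponent $n$ on the free term can be lowered without changing $\delta_E$. Let $p>n/2$. We say that the \emph{$L_p$ maximum principle} holds if
\[
\sup_{B_1}w\le C\|(a_{ij}D_{ij}w)^-\|_{L_p(B_1)},\qquad C=C(n,p,\lambda,\Lambda),
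\]
for all measurable symmetric $\lambda I\le(a_{ij})\le\Lambda I$ and all $w\in C^2(B_1)\cap C(\overline B_1)$ vanishing on $\partial B_1$. For $n=2$ it holds when $p>2\kappa/(\kappa+1)$, by \cite{AIM}. For $n\ge3$ it holds when $p>P_n(\kappa)$, where $P_n(\kappa)\in[n/2,n)$ is the explicit threshold of \cite[Theorem 1.2]{CTW}.

\begin{cor}\label{cLp}
Let $n\ge2$ and $p>n/2$, and suppose that the $L_p$ maximum principle holds. If $f\in L_p(B_1)$, $u\in W^2_p(B_1)$, and $-\P^+(D^2u)\le f$ a.e., then
\[
|B_{1/2}\cap\{|D^2u|>h\}|\le Ch^{-\delta_E}\big(\|f\|_{L_p(B_1)}+\|u\|_{L_\infty(B_1)}\big)^{\delta_E}
\]
for all $h>0$, with $C=C(n,p,\lambda,\Lambda)$.
\end{cor}
\begin{proof}
By approximation in $W^2_p(B_1)\subset C(\overline B_1)$, we may assume that $u\in C^\infty(\overline B_1)$ and $f=(-\P^+(D^2u))^+$. Then $f$ is Lipschitz. Since $\P^+$ is convex, the problem $-\P^+(D^2w)=f$ in $B_1$, $w=0$ on $\partial B_1$, has a solution $w\in C^2(B_1)\cap C(\overline B_1)$; see \cite{CC}. We have $0\le w\le C\|f\|_{L_p(B_1)}$. By subadditivity, $-\P^+(D^2(u-w))\le0$, so Theorem \ref{tE} applies to $u-w$.

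For $w$ we use the observation behind \cite[Corollary 4.2]{DK}. The inequality $\P^+(D^2w)\le0$ reads $(\Lambda-\lambda)|D^2w|\le-(\Lambda+\lambda)\Delta w$. Integrating against a cutoff function gives $\|D^2w\|_{L_1(B_{1/2})}\le C\|w\|_{L_\infty(B_1)}$. As $\delta_E<1$, Chebyshev's inequality gives the required bound for $|D^2w|$.
\end{proof}

\subsection{Parabolic Case}
Define
\[
\delta_\circ:=\frac2{1+\sqrt\kappa}\quad\mbox{if }n=1,\qquad
\delta_\circ:=(n+2)^{-n}\kappa^{-n^2/(n+1)}\quad\mbox{if }n\ge2 .
\]

\begin{thm}\label{tP}
Let $v$ be a subsolution of $v_t-\P^+(D^2v)=f$ in $Q_1$, and put $A=\|f\|_{L_{n+1}(Q_1)}+\|v\|_{L_\infty(Q_1)}$. Then
\[
|Q_{1/2}\cap\{\Theta_v>h\}|\le C(A/h)^{\delta_\circ}\quad\mbox{for all }h>0 .
\]
If $v$ is a strong subsolution, the same bound holds for $|v_t|+|D^2v|$ in place of $\Theta_v$. In particular, \eqref{par} holds for every $\delta<\delta_\circ$.
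\end{thm}

We use paraboloids whose speed in time is $\lambda c$ times their opening, where $c=\kappa^{n/(n+1)}$. This value balances the two cases in the next proof.

\begin{lem}\label{kernelP}
The number $\delta_\circ$ is admissible for $\Phi(w):=G(w_1,\dots,w_n)+cw_{n+1}$.
\end{lem}
\begin{proof}
Let $n=1$, so that $c=\sqrt\kappa$. Checking each quadrant, we find that
\begin{equation}\label{n1}
\Phi(w)\ \mbox{ has the same sign as }\ \sum_{i=1}^2(w_i^+-\sqrt\kappa\,w_i^-).
\end{equation}
In dimension two, $\int_0^1s^{-\eps}q_1'\,ds=\frac{\kappa-1}{1-\eps}-\frac{2\kappa}{2-\eps}$, so $\delta_E=2/(1+\kappa)$. Now apply Lemma \ref{kernel} in dimension two, with $\sqrt\kappa$ in place of $\kappa$.

Let $n\ge2$, $w\in[-1,\infty)^{n+1}$, and $\Phi(w)\le0$. If $w_1,\dots,w_n\ge0$, then $w_{n+1}\le0$ and $w_i\le c$, so $\Pi(w^+)\le(2c)^n$. Otherwise at most $n-1$ of $w_1,\dots,w_n$ are positive, and
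\[
\sum_{i=1}^nw_i^++cw_{n+1}^+\le n\kappa+c\le(n+1)\kappa .
\]
Since $1\le c\le\kappa$, this gives $\Pi(w^+)\le(n+2)^n\kappa^n/c=(n+2)^nc^n$. In both cases $\Pi(w^+)\le1/\delta_\circ$. For $0\le\sigma\le1$ we have
\[
\Pi(\sigma w)-1\le\Pi(\sigma w^+)-1\le\sigma(\Pi(w^+)-1).
\]
Hence the left side of \eqref{adm} is at most $\frac{\delta_\circ}{1-\delta_\circ}\big(\frac1{\delta_\circ}-1\big)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tP}]
\emph{Step 1: periodic functions.} Let $V$ be smooth on $X=\R^{n+1}/(2\Z)^{n+1}$, and put $b=\lambda c$. Let $z_1,\dots,z_n$ be the ordered eigenvalues of $-D^2V$, and let $z_{n+1}=V_t/b$. Then $V_t-\P^+(D^2V)=\lambda\Phi(z)$. Let $\Theta(x,t)$ be the least $a\ge1$ such that
\[
V(y,s)\le V(x,t)+DV(x,t)\cdot(y-x)+\tfrac a2|y-x|^2+ba(t-s)
\]
for all $y\in\R^n$ and $s\le t$. Then $\Theta$ is bounded and $z_i\ge-\Theta$ for all $i\le n+1$.

Given $a\ge1$ and $(p,\tau)\in\R^{n+1}$, the continuous function
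\[
s\mapsto\max_y\big[V(y,s)-\tfrac a2|y-p|^2\big]+ba(s-\tau)
\]
tends to $\pm\infty$ as $s\to\pm\infty$. Let $t$ be its first zero, and let $x$ be a maximizer at that time. Then $\Theta(x,t)\le a$, and at $(x,t)$
\[
p=x-\frac{DV}a,\qquad\tau=t+\frac1{ba}\Big(V-\frac{|DV|^2}{2a}\Big).
\]
These formulas define a smooth map of $X$ that sends $\{\Theta\le a\}$ onto $X$. They give
\[
d\tau=\Big(1+\frac{V_t}{ba}\Big)dt+\frac1{ba}DV\cdot dp,
\]
so the Jacobian is $\det(I-D^2V/a)(1+V_t/(ba))=\Pi(z/a)$. Thus \eqref{area} holds, and Lemmas \ref{tail} and \ref{kernelP} yield
\begin{equation}\label{perP}
m(\Theta+|V_t|+|D^2V|>h)\le Ch^{-\delta_\circ}\Big(1+\big\|(V_t-\P^+(D^2V))^+\big\|_{L_{n+1}(X)}^{n+1}\Big).
\end{equation}

\emph{Step 2: localization.} Assume $A=1$ and fix $\eta\in(0,1/8)$. Take $v_j$ from Lemma \ref{approx} with $D=\overline B_{7/8}\times[-7/8,-\eta/2]$ and $|v_j|\le2$. Let $g$ be as in the proof of Theorem \ref{tE}. Let $\phi$ be smooth with $|\phi|\le4$, $\phi=-4$ in $Q_{1/2}$, and $\phi=4$ outside $B_{3/4}\times(-3/4,3/4)$. Let $\omega(t)$ be smooth and nondecreasing, with $\omega=0$ for $t\le-2\eta$ and $\omega=10$ for $t\ge-\eta$. Set
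\[
V_j=\phi+g(v_j-\omega-\phi)\ \mbox{ in }D,\qquad V_j=\phi\ \mbox{ in }[-1,1]^{n+1}\setminus D .
\]
The two formulas agree near $\partial D$, and $V_j$ extends to a smooth periodic function. Because $\omega'\ge0$,
\[
(V_j)_t-\P^+(D^2V_j)\le\big((v_j)_t-\P^+(D^2v_j)\big)^+\chi_D+C\quad\mbox{in }[-1,1]^{n+1},
\]
with $C$ independent of $\eta$. For $t\le-2\eta$, the uniform limit of $V_j$ equals $v$ in $Q_{1/2}$ and is at least $v$ in $Q_1$. We now pass to the limit in \eqref{perP} as in the elliptic case. If $(x,t)\in Q_{1/2}$, $t<-2\eta$, and $\Theta_j(x,t)\le h$ for infinitely many $j$, then $\Theta_v(x,t)\le\max\{1,b\}h$. This gives the asserted bounds on $Q_{1/2}\cap\{t<-2\eta\}$, uniformly in $\eta$. It remains to let $\eta\to0$.
\end{proof}

\section{Optimality of the Exponents}
\subsection{Splitting processes}
In the elliptic case, a vector $z\in\R^n$ \emph{represents} the Hessian $D^2u=-\diag z$, and we call it \emph{good} if $G(z)<0$. In the parabolic case, a vector $(z,\nu)\in\R^{n+1}$ represents the pair $(D^2v,v_t)=(-\diag z,\lambda\nu)$, and we call it good if $G(z)+\nu<0$. Good vectors thus correspond to strict subsolutions with $f=0$.

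To \emph{split} an entry $r\in(r_-,r_+)$ into $\{r_-,r_+\}$ means to replace it by $r_+$ with probability $(r-r_-)/(r_+-r_-)$ and by $r_-$ otherwise, leaving the other entries unchanged. A \emph{splitting process} starts from a fixed vector and performs a bounded number of splittings. The choice of the next splitting, or the decision to stop, may depend on the earlier outcomes. The process is \emph{good} if every vector that can occur in it is good.

The following is a standard realization of laminates (compare \cite{AFS,CFM,DL}). We include the proof because we need the differential inequality at every point.

\begin{lem}\label{real}
Consider a good splitting process with final vector $Z$. Let $u_0$ be a polynomial whose derivatives are represented by the initial vector, and let $\Omega$ be a bounded open subset of $\R^n$ (of $\R^{n+1}$ in the parabolic case). There is $\varphi\in C_0^\infty(\Omega)$ with $|\varphi|\le1$ such that $u_0+\varphi$ is a strict subsolution with $f=0$ everywhere and, for each value $Z_0$ of $Z$, the derivatives of $u_0+\varphi$ are represented by $Z_0$ on a subset of $\Omega$ of measure at least $\frac34\mathbb P(Z=Z_0)|\Omega|$.
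\end{lem}
\begin{proof}
Consider first one splitting of an entry $r$ into $\{r_-,r_+\}$, with probabilities $p_\pm$, and let $\eta>0$. By mollifying a step function we obtain a smooth $1$-periodic function $\zeta$ with mean zero and values in $[r_--r,r_+-r]$, which equals $r_\pm-r$ on open intervals of length at least $(1-\eta)p_\pm$ in each period. Let $\zeta_1,\zeta_2$ be periodic with $\zeta_2'=\zeta_1$ and $\zeta_1'=\zeta$. Take $\chi\in C_0^\infty(\Omega)$ with $0\le\chi\le1$ and $\chi=1$ on an open set $\Omega'$ with $|\Omega'|\ge(1-\eta)|\Omega|$. Put
\[
\varphi=-\chi N^{-2}\zeta_2(Nx_i)\qquad\mbox{or}\qquad\varphi=\lambda\chi N^{-1}\zeta_1(Nt),
\]
according as the entry is $z_i$ or $\nu$.

Up to an error $O(1/N)$, which vanishes in $\Omega'$, the derivatives of $u_0+\varphi$ are represented by the original vector with $r$ replaced by $r+\chi\zeta\in[r_-,r_+]$. Since $G$ is increasing in each entry, this compact segment consists of good vectors. So for large $N$ the function $u_0+\varphi$ is a strict subsolution and $|\varphi|\le\eta$. Moreover, the two outcomes are attained exactly on disjoint open subsets of $\Omega'$ of measures at least $(1-\eta)^3p_\pm|\Omega|$.

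We repeat the construction inside these open sets, following the process. There are finitely many steps, so the lemma follows by taking $\eta$ small.
\end{proof}

\subsection{Elliptic Case}
The next theorem shows that Theorem \ref{tE} is optimal for all $n$ and $\kappa$.

\begin{thm}\label{sE}
Let $n\ge2$. For every $R>1$ there is $\varphi\in C_0^\infty(B_{1/2})$ with $|\varphi|\le1$ such that $u=\frac12|x|^2+\varphi$ satisfies $-\P^+(D^2u)<0$ in $\R^n$ and
\begin{equation}\label{lower}
|B_{1/2}\cap\{|D^2u|\ge h\}|\ge\tfrac12h^{-\delta_E}|B_{1/2}|\quad\mbox{for }1\le h\le R .
\end{equation}
Consequently, \eqref{ell} fails for every $\delta\ge\delta_E$, even for smooth $u$ and $f=0$. There is also a viscosity subsolution with $f=0$, smooth away from the origin, for which neither $|D^2u|$ nor $\Theta_u$ belongs to $L_{\delta_E}(B_{1/2})$.
\end{thm}
\begin{proof}
Choose $k$ with $\eps_k=\delta_E$, and write $\delta=\delta_E$, $\ell=n-k$, $L=L_k$. Thus $\ell L=k\kappa$. For a large integer $N$, let
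\[
\rho=R^{1/N}=1+\tau,\qquad L'=L/\rho^2 .
\]

\emph{Step 1: the process.} A \emph{state of level $a$} is a vector in $\{-a,L'a\}^n$ with fewer than $\ell$ positive entries. We start from $(-1,\dots,-1)$ and perform $N$ rounds. In a round starting from a state of level $a$, we split each entry into $\{-\rho a,\rho L'a\}$, treating the positive entries first. As soon as the vector has $\ell$ positive entries, the whole process stops. If this does not happen, the round ends in a state of level $\rho a$.

Every vector occurring in this round has at most $\ell$ positive entries, each at most $\rho L'a$. Its other entries are at most $-a$. Hence
\[
G(z)\le\ell\rho L'a-k\kappa a=k\kappa a(\rho^{-1}-1)<0,
\]
and the process is good. We also see that if the first $i$ rounds are survived, then the final vector has an entry at most $-\rho^i$.

Since the positive entries are treated first, a round is survived exactly when splitting all $n$ entries independently would give fewer than $\ell$ positive entries. A negative entry changes sign with probability
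\[
\frac{\tau}{\rho(1+L')}=\frac\tau{1+L}+O(\tau^2),
\]
and a positive entry changes sign with probability
\[
\frac{\tau L'}{\rho(1+L')}=\frac{\tau L}{1+L}+O(\tau^2).
\]

\emph{Step 2: an eigenfunction.} For $0\le j\le\ell$, let
\[
P_j(s)=(1-s)^{n-j}(1+Ls)^j,\qquad\psi_j=1-\delta\int_0^1s^{-\delta-1}(P_j(s)-1)\,ds .
\]
On $(0,1)$ the polynomials $P_j$ increase strictly with $j$, and $P_\ell=q_k$. Lemma \ref{kernel} therefore gives
\[
\psi_0>\psi_1>\dots>\psi_\ell=0 .
\]
Since $P_j(1)=0$, integration by parts shows that $\psi_j=-\int_0^1s^{-\delta}P_j'(s)\,ds$. We have
\[
P_{j+1}-P_j=\frac{(1+L)s}{1-s}P_j,\qquad P_{j-1}-P_j=-\frac{(1+L)s}{1+Ls}P_j,
\]
and hence, for $0\le j<\ell$,
\[
\frac{n-j}{1+L}(P_{j+1}-P_j)+\frac{jL}{1+L}(P_{j-1}-P_j)=-sP_j' .
\]
Here the second term is absent when $j=0$. Multiplying by $-\delta s^{-\delta-1}$ and integrating, we arrive at
\begin{equation}\label{eig}
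\frac{n-j}{1+L}(\psi_{j+1}-\psi_j)+\frac{jL}{1+L}(\psi_{j-1}-\psi_j)=-\delta\psi_j,\qquad0\le j<\ell .
\end{equation}

\emph{Step 3: the survival probability.} Let $Y_i=\psi_j$ if the first $i$ rounds are survived and lead to a state with $j$ positive entries, and let $Y_i=0$ otherwise. Two or more sign changes in one round have probability $O(\tau^2)$. By \eqref{eig} and $\psi_{\ell-1}>0$,
\[
\E Y_{i+1}\ge(1-\delta\tau-C\tau^2)\,\E Y_i\ge\rho^{-\delta-C'\tau}\,\E Y_i
\]
for small $\tau$, where $C$ and $C'$ depend only on $n$ and $\kappa$. Since $Y_0=\psi_0$ and $Y_i\le\psi_0$, the first $i\le N$ rounds are survived with probability at least $\rho^{-i\delta}R^{-C'\tau}$.

Given $h\in[1,R]$, let $i$ be the least integer with $\rho^i\ge h$. The final vector then has an entry at most $-h$ with probability at least
\[
(\rho h)^{-\delta}R^{-C'\tau}\ge\tfrac23h^{-\delta},
\]
provided that $N$ is large in terms of $R$, $n$, and $\kappa$. Lemma \ref{real} with $\Omega=B_{1/2}$ gives \eqref{lower}.

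\emph{Step 4: conclusion.} By \eqref{lower},
\[
\int_{B_{1/2}}|D^2u|^{\delta}dx\ge\tfrac\delta2|B_{1/2}|\log R,
\]
while $|u|\le2$ in $B_1$. So \eqref{ell} fails at $\delta_E$, and hence at every larger exponent.

Finally, let $x_i=4^{-i}e_1$ and $r_i=4^{-i-1}$ for $i\ge1$, and let $\varphi_i$ be the function just constructed for $R=\exp(r_i^{-n})$. The terms of the series in
\[
u(x)=\tfrac12|x|^2+\sum_{i\ge1}r_i^2\varphi_i\big((x-x_i)/r_i\big)
\]
have disjoint supports in $B_{1/2}$. The partial sums are smooth subsolutions and converge uniformly, so $u$ is a viscosity subsolution. It is smooth away from $0$, and each term contributes at least $\frac\delta2|B_{1/2}|$ to $\int|D^2u|^\delta$. Away from $0$ we have $D^2u\le\Theta_uI$ and $\Tr(D^2u)^-\le\kappa\Tr(D^2u)^+$. Thus $|D^2u|\le C\Theta_u$, and $\Theta_u\notin L_\delta(B_{1/2})$ as well.
\end{proof}

\begin{rem}
The formulas \eqref{values} are obtained as follows; compare the computations in \cite{NT26}. The relation \eqref{eig} holds for every $k$, with $\delta=\eps_k$. For $k=n-1$ it gives $\eps_{n-1}=n/((n-1)\kappa+1)$. For $n=3$ and $k=1$, it shows that $(1+\kappa/2)\eps_1$ is the smaller root of $y^2-(5+\kappa/2)y+6$, and then $\eps_1\le\eps_2$ for $\kappa\ge4$. As $\kappa\to\infty$, uniformly in $0<\delta\le1/2$,
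\[
J_k(\delta)=\delta L_k^{n-k}\Big(\int_0^1s^{n-k-1-\delta}(1-s)^k\,ds+O(\kappa^{-1})\Big).
\]
So $\eps_k$ is of order $\kappa^{k-n}$. For large $\kappa$ the minimum in \eqref{dE} is attained at $k=1$, and $\eps_1\sim n(n-1)L_1^{1-n}=n(n-1)^n\kappa^{1-n}$.
\end{rem}

\subsection{Parabolic Case}
We finish by proving the upper bounds for $\delta_P$. Together with Theorem \ref{tP}, they give result (2) of the introduction.

\begin{thm}\label{sP}
There is a constant $C(n)$ with the following property. Suppose that
\[
n=1\ \mbox{ and }\ \delta\ge\frac2{1+\sqrt\kappa},\qquad\mbox{or}\qquad n\ge2\ \mbox{ and }\ \delta\ge C(n)\kappa^{-n^2/(n+1)} .
\]
Then there are smooth functions $v_N$, uniformly bounded in $Q_1$, such that $(v_N)_t-\P^+(D^2v_N)<0$ and $\|D^2v_N\|_{L_\delta(Q_{1/2})}\to\infty$.
\end{thm}
\begin{proof}
Let $n=1$. Run the process from the proof of Theorem \ref{sE} in dimension two, with $\sqrt\kappa$ in place of $\kappa$, and identify its vectors with $(z,\nu/\sqrt\kappa)$. By \eqref{n1} it is a good parabolic process. Here $\ell=1$ and $L=\sqrt\kappa$, so $L'\ge1$ for small $\tau$. If $i$ rounds are survived, the final vector therefore has $|z|\ge\rho^i$. By Step 3 of that proof and Lemma \ref{real} with $\Omega=Q_{1/2}$, the integral of $|v_{xx}|^{2/(1+\sqrt\kappa)}$ is at least a positive constant times $\log R$. This proves the assertion for $n=1$.

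Let $n\ge2$. The time-independent functions of Theorem \ref{sE} cover all $\delta\ge1$. After enlarging $C(n)$, we may thus assume that $\kappa$ is large in terms of $n$. Put
\[
H=\frac\kappa{3n},\quad L=H^{n/(n+1)},\quad c_1=2nL,\quad\theta=\frac1{20n2^n},\quad\alpha=\theta L,\quad\beta=\theta H .
\]
Then $(1+\theta)^n\le1.1$. For large $\kappa$ we also have
\[
20\le\alpha\le\beta,\qquad c_1\le H/10,\qquad\alpha^{-n}\le\beta^{1-n},
\]
the last inequality because $\alpha^n\beta^{1-n}=\theta H^{1/(n+1)}$.

\emph{Step 1: the process.} Let $j$ denote the number of positive entries of $z$. There are two kinds of states $(z,\nu)$ of level $a$:
\begin{itemize}
\item \emph{type I}: $z\in\{-a,La\}^n$, $j\le n-1$, and $\nu=-c_1a$;
\item \emph{type II}: $z\in\{-a,Ha\}^n$, $j\le n-2$, $\nu\in\{-c_1a,Ha\}$, and either $j\ge1$ or $\nu>0$.
\end{itemize}
We start from $z=(-1,\dots,-1)$, $\nu=-c_1$, and perform $N$ rounds. A round starting at level $a$ begins by splitting $\nu$ into $\{-2c_1a,2Ha\}$. It continues in one of two ways.
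\begin{itemize}
\item[(a)] If the state was of type I and the new $\nu$ is negative, split each entry of $z$ into $\{-2a,2La\}$. The process stops if all $n$ outcomes are positive.
\item[(b)] Otherwise, split each entry of $z$ into $\{-2a,2Ha\}$, treating the positive entries first. The process stops as soon as $n-1$ entries of $z$ equal $2Ha$.
\end{itemize}
If the process does not stop, the round ends in a state of level $2a$.

In (a), we have $G(z)+\nu\le2nLa-2c_1a<0$. In the splitting of $\nu$ and in (b), the vector $z$ always has an entry at most $-a$, and all entries of $(z,\nu)$ are at most $2Ha$. Hence $G(z)+\nu\le2nHa-\kappa a<0$. The process is therefore good.

\emph{Step 2: a Lyapunov function.} Let $\gamma=2$ if $\nu>0$ and $\gamma=1$ otherwise. Define
\[
W=\alpha^{j-n}\ \mbox{ for type I},\qquad W=\gamma\beta^{j-n+1}\ \mbox{ for type II},
\]
and set $W=1$ once the process has stopped. Then $W\le1/2$ at every state. We claim that the value $W'$ after one round, starting from any state, satisfies
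\begin{equation}\label{drift}
\E W'\le W+\tfrac12\alpha^{-n}.
\end{equation}

Let $\gamma'$ be the new value of $\gamma$. Let $j'$ be the number of positive entries that would result from splitting all $n$ entries of $z$ independently, without stopping. In case (a), $W'=\alpha^{j'-n}$. In case (b), $W'\le\gamma'\beta^{j'-n+1}$. Indeed, the process stops exactly when $j'\ge n-1$, and a return to type I gives $W'=\alpha^{-n}\le\beta^{1-n}$.

Let $M\in\{L,H\}$. An entry $r$ split into $\{-2a,2Ma\}$ becomes positive with probability $(r+2a)/(2(M+1)a)$. This is at most $1/(2M)$ if $r=-a$, at most $0.55$ if $r=Ma$, and at most $L/H$ if $r=La$ and $M=H$. The corresponding factor in $\E(\theta M)^{j'}$ is therefore at most
\[
1+\theta,\qquad1+0.55\,\theta M\le0.6\,\theta M,\qquad1+\alpha\le2\alpha,
\]
respectively. Likewise, the new $\nu$ is positive with probability at most $c_1/(2H)$ if $\nu<0$, and at most $0.55$ if $\nu>0$. So $\E\gamma'\le1.1\gamma$ in all cases, and $\E\gamma'\le0.8\gamma$ if $\nu>0$.

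From a state of type II, the variables $\gamma'$ and $j'$ are independent, and
\[
\E W'\le1.1\,(0.6)^j\,\frac{\E\gamma'}\gamma\,W\le W,
\]
because either $j\ge1$ or $\nu>0$. From a state of type I, cases (a) and (b) together give
\[
\E W'\le1.1\,(0.6)^j\alpha^{j-n}+\frac{c_1}{2H}\cdot2\cdot1.1\,(2\alpha)^j\beta^{1-n}.
\]
By the choice of $L$,
\[
\frac{c_1}H\,\alpha^n\beta^{1-n}=2n\theta L^{n+1}H^{-n}=2n\theta .
\]
As $j\le n-1$, the second term in the bound for $\E W'$ is at most $1.1\,n2^n\theta W\le0.1W$. Thus $\E W'\le W$ if $j\ge1$, and $\E W'\le1.2\,\alpha^{-n}$ if $j=0$. This proves \eqref{drift}.

\emph{Step 3: conclusion.} Since $1-W\ge1/2$ at every state, \eqref{drift} implies
\[
\E(1-W')\ge(1-\alpha^{-n})(1-W).
\]
The same inequality is trivial after stopping. So all $N$ rounds are survived with probability at least $\frac12(1-\alpha^{-n})^N$, and in that event $z$ has an entry equal to $-2^N$. Apply Lemma \ref{real} with $\Omega=Q_{1/2}$ and the polynomial $\frac12|x|^2-\lambda c_1t$. We obtain smooth strict subsolutions $v_N$, bounded in $Q_1$ uniformly in $N$, with
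\[
\int_{Q_{1/2}}|D^2v_N|^\delta\,dx\,dt\ge\tfrac38|Q_{1/2}|\,\big(2^\delta(1-\alpha^{-n})\big)^N .
\]
Because $\alpha^{-n}\le1/20$, the right side tends to infinity whenever
\[
\delta\ge2\alpha^{-n}=2\theta^{-n}\Big(\frac\kappa{3n}\Big)^{-n^2/(n+1)} .\qedhere
\]
\end{proof}

\end{document}
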